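# The Hardest Tractable CSPs under Local Consistency Reductions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dalmau and Opršal asked for an evidently tractable problem to which all tractable finite-domain Constraint Satisfaction Problems (CSPs) reduce by local consistency. Their candidate, linear equations over the integers, was refuted by Lichter and Pago with counterexamples that are Mal'cev and even group CSPs.

We show that no group CSP, Mal'cev CSP, or CSP with few subpowers can take its place. There is a tractable three-element template that reduces to no template, finite or infinite, with a cube polymorphism. Even if local consistency, linear programming, and calls to such templates are interleaved freely, $\Omega(n)$ rounds of calls are needed on instances with $n$ variables, and this is tight. On the positive side, we deduce from a recent theorem of Zhuk that a correct target is obtained by adding one element to the integers.

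## 1. Introduction

The CSP over a relational structure $\mathbb A$, called the *template*, asks whether a given finite structure has a homomorphism to $\mathbb A$. For finite $\mathbb A$, the problem is solvable in polynomial time if $\mathbb A$ has a weak near unanimity (wnu) polymorphism, and is NP-complete otherwise [7, 22]. We call finite templates of the first kind *tractable*.

Feder and Vardi [15] explained the tractable cases known to them by two mechanisms, Datalog and group theory. The second was later extended to Mal'cev templates [9], and then to templates with few subpowers, which are those with a cube polymorphism [4, 17]. Algorithms for the remaining cases interleave the two mechanisms in intricate ways [7, 8, 19, 22]. Is the interleaving necessary, or can one apply the two mechanisms one after the other?

Dalmau and Opršal [14] supplied a precise setting for this question. Their *Datalog$^\cup$ reductions* have the same power as enforcing $k$-consistency and then performing a gadget replacement. They proposed to explain tractability by reducing every tractable CSP to a small class of evidently tractable problems, and conjectured that linear equations over $\mathbb Z$ suffice.

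Lichter and Pago [18] disproved the conjecture with a seven-element Mal'cev template. They also showed that affine algorithms fail on a coset template over a symmetric group. These examples lie within the second mechanism. They therefore leave open which target is the right one, and in particular whether nonabelian groups, Mal'cev templates, or templates with few subpowers would do. We answer both questions.

### 1.1. A universal target

In Section 3 we define templates $\mathbb G_m$ of *guarded linear equations* on $\mathbb Z_m\cup\{\bot\}$, where $\mathbb Z_0=\mathbb Z$. Their CSPs are decided by repeatedly solving linear systems.

**Theorem 1.1.** *The CSP over every tractable template has a Datalog$^\cup$ reduction to $\mathrm{CSP}(\mathbb G_0)$.*

The depth of this statement lies in Zhuk's recent theorem on universal algorithms [24]. We show that the whole of his algorithm, including its outer loop, can be encoded in one system of guarded equations.

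### 1.2. Targets that fail

Our main result says that a target of a new kind is unavoidable.

**Theorem 1.2.** *The three-element template $\mathbb G_2$ is tractable, but its CSP has no Datalog$^\cup$ reduction to the CSP over any template with a cube polymorphism.*

We prove more. Suppose that an algorithm may call such CSPs in several rounds, with parameters, and may run Datalog programs and linear programs between the rounds. Then it needs a linear number of rounds to solve $\mathrm{CSP}(\mathbb G_2)$ (Theorem 4.1). We also give a template with few subpowers that reduces to no Mal'cev template (Theorem 4.3). None of these results uses a complexity-theoretic assumption.

The obstacle in the proofs is that an arbitrary cube operation offers no linear structure to calculate with. We work instead with explicit terms that cancel on every small set of variables.

### 1.3. Related work

The closest earlier work is [18], from which we take the idea of parity systems that can be switched off by an extra domain element. The local satisfiability of parity systems on well-connected graphs is classical [1, 16]. For affine targets, our cancelling terms play the role of the designs used in Nullstellensatz lower bounds for induction and pebbling principles [10, 11].

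The algebra behind $\mathbb G_2$ is a known minimal Taylor algebra (see [23]) and a semilattice of Mal'cev blocks in the sense of [8]. Our guards are a version of the relation $B(x)\vee(y=z)$, which describes strongly projective subuniverses [2, Proposition 7.3]. The preprint [25] compares $\mathrm{CSP}(\mathbb Z_2)$ with what appears to be a close relative of $\mathbb G_2$ under a related kind of reduction. We claim no priority for the special case of Theorem 1.2 with target $\mathbb Z_2$.

### 1.4. Organization of the paper

Part I introduces the model and states the results. Part II contains the proofs.

# Part I. Main results

## 2. Basics

### 2.1. Templates and cube operations

Templates are nonempty and may be infinite. Instances are finite, and their elements are called *variables*. A *polymorphism* of a template is an operation that preserves all its relations.

**Definition 2.1.** Let $\ell\ge2$. An operation $c\colon B^N\to B$ is an *$\ell$-cube operation* if there are sets $U_1,\dots,U_\ell$ with union $\{1,\dots,N\}$ such that, for all $j$ and all $x,y\in B$,
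$$c(z_1,\dots,z_N)=x\quad\text{whenever } z_q=y \text{ for } q\in U_j \text{ and } z_q=x \text{ for } q\notin U_j .$$

Cube operations are idempotent. A *Mal'cev operation* satisfies $p(y,y,x)=p(x,y,y)=x$, so it is a 2-cube operation. An example is $xy^{-1}z$ in a group, which preserves all coset relations. An $\ell$-ary near unanimity operation is an $\ell$-cube operation. A finite template has few subpowers if and only if it has an $\ell$-cube polymorphism for some $\ell$ [4].

### 2.2. Reductions and programs

Datalog programs may use equality, but not negation or inequality. In a *Datalog$^\cup$ reduction*, the variables of the output instance form a disjoint union of finitely many Datalog-definable sets of tuples of input variables. The constraints of each type form a finite union of Datalog-definable relations on these tuples. Such reductions compose and include gadget reductions [14]. We write $\mathbb A\le\mathbb B$ if there is one from $\mathrm{CSP}(\mathbb A)$ to $\mathrm{CSP}(\mathbb B)$.

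Our main lower bound concerns a stronger model, in which the target can be called repeatedly.

**Definition 2.2.** A *test* over a signature $\tau$ consists of a template $\mathbb B$, function symbols $f_1,\dots,f_s$, a tuple $\mathbf p$ of parameter variables, and finitely many rules
$$\psi\ \to\ R\big(f_{i_1}(\mathbf y_1),\dots,f_{i_q}(\mathbf y_q)\big).$$
Here $\psi$ is a conjunction of $\tau$-atoms and equalities, $R$ is a relation of $\mathbb B$, and the $\mathbf y_i$ are tuples of variables.

The test *succeeds* at a tuple $\mathbf a$ of a $\tau$-structure $\mathbb X$ if the $f_i$ can be interpreted as functions from powers of $X$ to $B$ so that all rules hold under every evaluation sending $\mathbf p$ to $\mathbf a$. The test *defines* the set of tuples at which it does not succeed.

We speak of an *$\ell$-cube test* if $\mathbb B$ has an $\ell$-cube polymorphism. We speak of a *convex test* if $B=\mathbb Q$ and all relations of $\mathbb B$ are convex.

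**Definition 2.3.** A *program of order $\ell$* is a finite sequence of *stages*, each of which expands the current structure by new relations. A stage is one of the following:

- a Datalog program;
- a finite set of convex tests;
- a finite set of $\ell$-cube tests, possibly over different templates.

The program *rejects* its input if a designated nullary relation holds at the end. Its *width* is the largest number of variables in a rule, where all parameters of a test are counted in each of its rules. Its *depth* is the number of stages of the third kind.

A Datalog$^\cup$ reduction to a template with a cube polymorphism gives a program of depth one. A Datalog stage computes the relations that define the output instance. A parameter-free test then asks for a solution of that instance, using one function symbol for each set in the disjoint union.

## 3. Guarded equations

**Definition 3.1.** Let $m=0$ or $m\ge2$. The template $\mathbb G_m$ has domain $\mathbb Z_m\cup\{\bot\}$. We call $\bot$ *dead* and the other elements *live*. The relations are $\{\bot\}$, $\mathbb Z_m$, and $R_0,R_1$, where $R_\varepsilon(g,x,y,z)$ holds if

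- $x,y,z$ are all dead, or
- $x,y,z$ are all live, and $g$ is live or $x+y=z+\varepsilon$.

Thus an equation is enforced when its *guard* $g$ is dead. The variables of a contradictory system must die, and this may activate further equations.

The template $\mathbb G_2$ has the following ternary wnu polymorphism. It returns $x+y+z$ if all three arguments are live, $\bot$ if none is, and the first live argument otherwise. Applied to three tuples of $R_\varepsilon$, it yields in the last three coordinates a dead triple, one of the given live triples, or the sum of three live triples. The resulting guard is dead only if all three guards are, and then every live triple involved satisfies the equation. So $\mathbb G_2$ is tractable. There is also a direct algorithm.

**Proposition 3.2.** *$\mathrm{CSP}(\mathbb G_m)$ is solvable in polynomial time. For every $n$, a program of order 2, width 5, and depth $n$ decides all its instances with at most $n$ variables.*

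The next theorem refines Theorem 1.1, which is trivial for one-element templates.

**Theorem 3.3.** *Let $\mathbb A$ be a tractable template with $|A|\ge2$.*

1. *$\mathbb A\le\mathbb G_0$.*
2. *$\mathbb A\le\mathbb G_m$, where $m$ is the product of all primes $p\le|A|$.*
3. *If $\mathbb A$ contains all unary relations, then $\mathbb A\le\mathbb G_2$.*

A finite template without a wnu polymorphism admits a gadget reduction from every finite template [3, 20]. Hence the conjecture of Dalmau and Opršal becomes true when $\mathbb Z$ is replaced by $\mathbb G_0$: every finite-domain CSP admits a Datalog$^\cup$ reduction from 3-coloring or to $\mathrm{CSP}(\mathbb G_0)$.

## 4. Lower bounds

**Theorem 4.1.** *For all $k,d\ge1$ and $\ell\ge2$ there is an unsatisfiable instance $\mathbb X$ of $\mathrm{CSP}(\mathbb G_2)$ with*
$$O\big(d\,\ell^2\,k^{1+2\log_2\ell}\big)$$
*variables and the following property. Every program of order $\ell$, width at most $k$, and depth at most $d$ that rejects $\mathbb X$ also rejects the satisfiable instance $\mathbb G_2$.*

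The case $d=1$ gives Theorem 1.2. For fixed width and order, Theorem 4.1 and Proposition 3.2 show that the depth needed for $n$ variables is $\Theta(n)$, even if the program may depend on $n$.

The theorem also applies to concrete algorithms. By a *pass* of a singleton algorithm we mean that all its singleton checks are run simultaneously and all values or partial solutions that fail are deleted.

**Corollary 4.2.**

1. *At every fixed level, cohomological consistency [21] and Zhuk's algorithm $\mathrm{Singl}(\mathrm{AC}+\mathrm{AIP}^k)$ [24] need $\Omega(n)$ passes on $\mathrm{CSP}(\mathbb G_2)$.*
2. *Both $\mathbb Z$-affine $k$-consistency [14] and the $k$-th level of BLP+AIP [6, 12] accept an unsatisfiable instance of $\mathrm{CSP}(\mathbb G_2)$ with $O(k^3)$ variables.*

The instances in [18] have linear size, but their template has seven elements. Three elements are the minimum, since these algorithms solve all tractable Boolean CSPs [6, 14].

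Mal'cev targets already fail within the class of templates with few subpowers.

**Theorem 4.3.** *There is a five-element template $\mathbb C$ with few subpowers such that $\mathbb C\not\le\mathbb B$ for every template $\mathbb B$ with a Mal'cev polymorphism.*

**Corollary 4.4.** *Each of the following classes of finite templates is properly contained in the next:*

1. *those that Datalog$^\cup$-reduce to linear equations over $\mathbb Z$;*
2. *those that Datalog$^\cup$-reduce to a template with a Mal'cev polymorphism;*
3. *those that Datalog$^\cup$-reduce to a template with a cube polymorphism;*
4. *the tractable templates.*

The first of these three separations is due to Lichter and Pago [18].

# Part II. Technical details

## 5. Preliminaries

If the arguments of an operation $t$ are indexed by a finite set $\Omega$, we write $t\langle a_\omega\rangle_{\omega}$ for its value at $(a_\omega)_{\omega\in\Omega}$. A *$c$-term* is an operation in the clone generated by $c$.

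### 5.1. Passing through a stage

Fix $k$ and two finite structures $\mathbb X,\mathbb A$ of the same signature. A *family* is a set $\mathcal H$ of partial maps from $X$ to $A$ that have domains of size at most $k$, closed under restrictions. Let $h\in\mathcal H$ have domain $S$. A *window* for $h$ is a set $T$ with $S\subseteq T\subseteq X$ and $|T|\le k$. We write $\mathcal H(h,T)$ for the set of extensions of $h$ in $\mathcal H$ with domain $T$.

**Definition 5.1.** A family $\mathcal H$ *has local distributions* if for every $h\in\mathcal H$ there are rational probability distributions $\mu_T$ on $\mathcal H(h,T)$, one for each window $T$, such that $\mu_T$ is the marginal of $\mu_{T'}$ whenever $T\subseteq T'$.

**Definition 5.2.** Let $c$ be an operation on $B$, and let $\mathcal H'\subseteq\mathcal H$ be families. We say that $\mathcal H$ *supports $\mathcal H'$ over $c$* if for every $h\in\mathcal H'$ there are a $c$-term $t$ and total maps $\alpha_\omega\colon X\to A$ with the following property. For each window $T$ for $h$ there are a $c$-term $t'$ and maps $g_\eta\in\mathcal H(h,T)$ such that
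$$t\langle\varphi(\alpha_\omega|_T)\rangle_\omega=t'\langle\varphi(g_\eta)\rangle_\eta\qquad\text{for all }\varphi\colon A^T\to B. \tag{1}$$

**Lemma 5.3.** *Let $\mathcal H$ be a family of partial homomorphisms from $\mathbb X$ to $\mathbb A$. Apply the same stage, of width at most $k$, to both structures.*

1. *If the stage is a Datalog or convex stage and $\mathcal H$ has local distributions, then the members of $\mathcal H$ are partial homomorphisms between the expansions.*
2. *If the stage consists of tests, and the template of each test has a polymorphism over which $\mathcal H$ supports $\mathcal H'$, then the members of $\mathcal H'$ are partial homomorphisms between the expansions.*

*Proof.* Let $Q$ be a new relation, $\mathbf a$ a tuple, and $h$ a map in the relevant family that is defined on $\mathbf a$. We must show that $\mathbf a\in Q^{\mathbb X}$ implies $h(\mathbf a)\in Q^{\mathbb A}$. After restricting $h$, we may assume that its domain $S$ is the set of entries of $\mathbf a$.

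For a Datalog stage, use induction on the derivation of $Q(\mathbf a)$. The elements used in the last rule application form a window $T$. The set $\mathcal H(h,T)$ carries a probability distribution, so it contains some $g$. By induction $g$ preserves all facts in the body of the rule. The same rule therefore derives $Q(h(\mathbf a))$ in $\mathbb A$.

Now let $Q$ be defined by a test that succeeds at $h(\mathbf a)$ in $\mathbb A$, by means of functions $f_i$. We construct functions $f_i'$ showing that it succeeds at $\mathbf a$ in $\mathbb X$.

For a convex test, let $f_i'(\mathbf x)$ be the expectation of $f_i(g(\mathbf x))$ for $g$ drawn from $\mu_{S\cup\mathbf x}$. If $|S\cup\mathbf x|>k$, this value occurs in no rule application and is chosen arbitrarily. In item 2, put
$$f_i'(\mathbf x)=t\langle f_i(\alpha_\omega(\mathbf x))\rangle_\omega .$$

Consider an evaluation of a rule in $\mathbb X$ that sends $\mathbf p$ to $\mathbf a$ and satisfies the premise. Its range is a window $T$. Write the required conclusion as $(f'_{i_1}(\mathbf x_1),\dots,f'_{i_q}(\mathbf x_q))\in R$. Every $g\in\mathcal H(h,T)$ preserves the premise and sends $\mathbf a$ to $h(\mathbf a)$, so
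$$\big(f_{i_1}(g(\mathbf x_1)),\dots,f_{i_q}(g(\mathbf x_q))\big)\in R .$$
In the convex case the required tuple is the $\mu_T$-average of these tuples. In item 2 it is obtained by applying $t'$ to them, by (1). In both cases it lies in $R$. ∎

### 5.2. Parity systems

There is a constant $\gamma>0$ such that, for every even $W\ge4$, some connected cubic graph $\Gamma=(V,E)$ on $W$ vertices has at least $\gamma|U|$ edges leaving each set $U$ of at most $W/2$ vertices [5]. Fix such a graph with $W>2k/\gamma$.

Let $F\subseteq E$ with $|F|\le k$. Then $\Gamma-F$ has a component with more than $W/2$ vertices, since otherwise $2|F|\ge\gamma W$. Denote its vertex set by $\beta(F)$. We have $\beta(\emptyset)=V$, and $F\subseteq F'$ implies $\beta(F')\subseteq\beta(F)$. A vertex all of whose edges lie in $F$ is not in $\beta(F)$.

Fix $\chi\colon V\to\mathbb Z_2$ with $\sum_v\chi(v)=1$. For $a\in\mathbb Z_2^E$, let
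$$\partial a=\Big\{v\in V:\sum_{e\ni v}a(e)\ne\chi(v)\Big\}$$
be the set of violated vertices. Summing over all vertices shows that $|\partial a|$ is odd, so $\partial a\neq\emptyset$. Adding to $a$ the indicator vector of a path between two distinct vertices changes the status of exactly these two vertices.

**Lemma 5.4.** *Let $a\in\mathbb Z_2^E$, $M\subseteq V$, and $F\subseteq E$ with $|F|\le k$. Suppose that $\partial a\subseteq M\cup\beta(F)$.*

1. *For every $w\in\beta(F)$ there is $a'$ with $a'|_F=a|_F$ and $\partial a'\subseteq M\cup\{w\}$.*
2. *There are rational distributions $\nu_{F'}$ on $\mathbb Z_2^{F'}$, for $F'\supseteq F$ with $|F'|\le k$, that are compatible under marginals. Each outcome of $\nu_{F'}$ extends to some $a'$ with $a'|_F=a|_F$ and $\partial a'\subseteq M\cup\beta(F')$.*

*Proof.* Put $Z=\partial a\setminus\beta(F)$, so $Z\subseteq M$. For $w\in\beta(F)$ let
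$$K_w=\{a'\in\mathbb Z_2^E: a'|_F=a|_F,\ \partial a'\setminus\{w\}=Z\}.$$
Add to $a$ a path in $\Gamma-F$ from each vertex of $\partial a\cap\beta(F)$ to $w$. The result lies in $K_w$, which proves item 1.

Let $\nu_{F'}$ be the projection to $F'$ of the uniform distribution on $K_w$, for some $w\in\beta(F')$. This does not depend on $w$. Indeed, if $|Z|$ is odd, then every $a'\in K_w$ has $\partial a'=Z$, and all the sets $K_w$ coincide. If $|Z|$ is even, then every $a'\in K_w$ has $\partial a'=Z\cup\{w\}$. Adding a path from $w$ to $w'$ in $\Gamma-F'$ is then a bijection $K_w\to K_{w'}$ that keeps the values on $F'$.

For $F'\subseteq F''$ we may use the same $w\in\beta(F'')$ for both distributions, so they are compatible. ∎

Taking $F=M=\emptyset$ in item 1, we fix for each $w\in V$ a vector $b_w$ with $\partial b_w=\{w\}$.

## 6. Proofs for Section 3: Guarded equations

### 6.1. The algorithm

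*Proof of Proposition 3.2.* Let $\sim$ be the least equivalence on the variables that relates $x,y,z$ for each constraint $R_\varepsilon(g,x,y,z)$. In a solution, each class of $\sim$ is entirely dead or entirely live.

Let $\Delta_0$ be the union of the classes that contain a variable constrained to $\{\bot\}$. Given $\Delta_i$, consider for each class the equations on it whose guards lie in $\Delta_i$. Obtain $\Delta_{i+1}$ by adding all classes for which these equations have no solution in $\mathbb Z_m$. The sequence stabilizes at $\Delta_n$, and by induction every solution is dead on $\Delta_n$.

Conversely, assign $\bot$ on $\Delta_n$, and on each other class take a solution of the equations with guards in $\Delta_n$. This satisfies every constraint, except those that require a variable of $\Delta_n$ to be live. So the instance is unsatisfiable exactly when there is such a constraint.

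Datalog defines $\sim$, $\Delta_0$, the unions, and the final check. The classes added in step $i+1$ are defined by the test over $\mathbb Z_m$ with parameter $p$ and rules
$$p\sim x\ \wedge\ \Delta_i(g)\ \wedge\ R_\varepsilon(g,x,y,z)\ \to\ f(x)+f(y)=f(z)+\varepsilon .$$
Its template has the Mal'cev polymorphism $x-y+z$. ∎

### 6.2. Universality

We first recall Zhuk's algorithm. A *position* of an instance $\mathbb X$ of $\mathrm{CSP}(\mathbb A)$ is a variable or a constraint. A *choice* is a pair $(y,b)$, where either $y$ is a variable and $b\in A$, or $y$ is a constraint and $b$ is a tuple of its relation.

The linear system $L_k(\mathbb X)$ has an unknown $\lambda(S)$ for each set $S$ of at most $k$ choices. It requires $\lambda(\emptyset)=1$, and $\lambda(S)=0$ if $S$ contains two different choices at one position. For $|S|<k$ it also requires
$$\sum_b\lambda(S\cup\{(y,b)\})=\lambda(S),\qquad \sum_{\mathbf b:\,b_j=a}\lambda(S\cup\{(C,\mathbf b)\})=\lambda(S\cup\{(x_j,a)\})$$
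for all positions $y$, constraints $C=R(x_1,\dots,x_r)$, indices $j$, and $a\in A$.

The algorithm maintains a domain for each variable, initially $A$. To check a value $a$ for a variable $x$, it fixes $x=a$, enforces arc consistency, and solves over $\mathbb Z_m$ the system $L_k(\mathbb X)$ restricted to the remaining choices. If this fails, $a$ is deleted from the domain of $x$. The checks are repeated until nothing changes, and the algorithm accepts if no domain has become empty.

**Theorem 6.1** (Zhuk [24, Theorems 1.1 and 1.5]). *Let $\mathbb A$ be tractable with $|A|\ge2$. The algorithm decides $\mathrm{CSP}(\mathbb A)$ if $k=\lfloor|A|/2\rfloor$ and $m$ is either 0 or the product of all primes $p\le|A|$. If $\mathbb A$ contains all unary relations, it also does so with $k=1$ and $m=2$.*

In [24] the primes are treated one at a time, which is equivalent by the Chinese remainder theorem.

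**Lemma 6.2.** *The following relations have primitive positive definitions in $\mathbb G_m$:*

1. *$x$ is dead if and only if $y$ is dead;*
2. *for any linear equation in $x_1,\dots,x_q$ with integer coefficients: all $x_i$ are dead, or all are live and the equation holds unless $g$ is live;*
3. *if $x_1,\dots,x_q$ are all dead, then $y$ is dead.*

*Proof.* Let $o$ be a variable constrained to $\{\bot\}$. Relation 1 is defined by $\exists z\,R_0(o,x,y,z)$. We say that it *ties* $x$ to $y$.

For relation 2, tie all the $x_i$ to two new variables $e_0,e_1$, and impose $R_\varepsilon(o,e_\varepsilon,e_\varepsilon,e_\varepsilon)$. When live, these variables equal 0 and 1. Write the equation with nonnegative coefficients on both sides. Compute its two sides $u,v$ by repeated use of $R_0(o,\cdot,\cdot,\cdot)$, and impose $R_0(g,u,e_0,v)$.

For relation 3 with $q=2$, tie a new variable $z$ to $y$ and impose $R_0(x_1,z,z,z)$ and $R_1(x_2,z,z,z)$. These are unsatisfiable exactly when $y$ is live and $x_1,x_2$ are dead. The case $q=0$ is the relation $\{\bot\}$, and the other cases follow by identifying variables and chaining. ∎

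*Proof of Theorem 3.3.* Take $k$ and $m$ from Theorem 6.1. Given $\mathbb X$, we construct an instance $\mathbb Y$. For each pair $s=(x,a)$ of a variable and a value, $\mathbb Y$ has a variable $u_s$, a variable $v_{s,\kappa}$ for each choice $\kappa$, and a copy $\lambda_s(S)$ of each unknown of $L_k(\mathbb X)$. Using Lemma 6.2, we impose the following constraints.

- **(a)** For each $x$, not all the variables $u_{(x,a)}$ are dead.
- **(b)** For $s=(x,a)$ and $b\ne a$, the variable $v_{s,(x,b)}$ is dead. If $u_{s'}$ is dead, then so is $v_{s,s'}$, for all $s,s'$.
- **(c)** Let $C=R(x_1,\dots,x_r)$ be a constraint. If $v_{s,(x_j,b_j)}$ is dead, then so is $v_{s,(C,\mathbf b)}$. If all $v_{s,(C,\mathbf b)}$ with $b_j=a'$ are dead, then so is $v_{s,(x_j,a')}$.
- **(d)** The variables $\lambda_s(S)$ are tied to $u_s$ and, when live, satisfy $L_k(\mathbb X)$.
- **(e)** For each $\kappa\in S$, the equation $\lambda_s(S)=0$ is imposed with guard $v_{s,\kappa}$.

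To see that this is a Datalog$^\cup$ reduction, represent each set $S$ by all lists of length at most $k$ that enumerate it, and add equations between the corresponding copies. Every variable and constraint of $\mathbb Y$ is then indexed by a bounded tuple of variables of $\mathbb X$ satisfying a conjunction of atoms and equalities. Only finitely many types of constraint occur, and we replace each by its primitive positive definition.

Suppose that $h$ is a solution of $\mathbb X$. For $s=(x,a)$ with $a\ne h(x)$, let $u_s$ and all $v_{s,\kappa}$ and $\lambda_s(S)$ be dead. For the other pairs $s$, let $u_s$ be live, and let $v_{s,\kappa}$ be live exactly when $\kappa$ agrees with $h$. For these $s$, put $\lambda_s(S)=1$ if all choices in $S$ agree with $h$, and $\lambda_s(S)=0$ otherwise. This solves $\mathbb Y$.

Conversely, take a solution of $\mathbb Y$. The sets $D_x=\{a: u_{(x,a)}\text{ is live}\}$ are nonempty by (a). We claim that Zhuk's algorithm never deletes a value in these sets.

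Suppose that none has been deleted so far. Let $s=(x,a)$ with $a\in D_x$, and let $K$ be the set of choices $\kappa$ with $v_{s,\kappa}$ live. By (d) and (e), $\lambda_s$ solves $L_k(\mathbb X)$ and vanishes on sets not contained in $K$. In particular $K$ contains a choice at every position $y$, because $\sum_b\lambda_s(\{(y,b)\})=1$. By (b), the choices of $K$ at variables lie in the current domains, and the only one at $x$ is $a$. By (c), $K$ is arc consistent. So $K$ survives arc consistency after $x=a$ is fixed, and $\lambda_s$ solves the restricted system. This proves the claim.

The algorithm therefore accepts $\mathbb X$, and $\mathbb X$ is satisfiable by Theorem 6.1. ∎

## 7. Proofs for Section 4: Lower bounds

### 7.1. Cancelling terms

The next lemma is the only place in the proof of Theorem 4.1 where the cube identities are used. It combines nonempty subsets of a set $I$ into something that looks like the empty set on every small part of $I$.

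**Lemma 7.1.** *Let $c$ be an $\ell$-cube operation on $B$, let $r\ge0$, and let $I$ be a finite set with $|I|\ge\ell^r$. There is a $c$-term $t$, with arguments indexed by the nonempty subsets $P\subseteq I$, such that*
$$t\langle\varphi(P\cap J)\rangle_P=\varphi(\emptyset)$$
*for every $J\subseteq I$ with $|J|<2^r$ and every map $\varphi$ from the subsets of $J$ to $B$.*

*Proof.* We use induction on $r$. For $r=0$ we have $J=\emptyset$, and any projection works.

For $r\ge1$, partition $I$ into sets $I_1,\dots,I_\ell$ of size at least $\ell^{r-1}$. Let $t_j$ be the term for $I_j$ and $r-1$. Define
$$t\langle x_P\rangle_P=t_1\Big\langle\cdots t_\ell\big\langle c(x_{Q_1},\dots,x_{Q_N})\big\rangle_{P_\ell}\cdots\Big\rangle_{P_1},\qquad Q_q=\bigcup_{j:\,q\in U_j}P_j ,$$
where $P_j$ ranges over the nonempty subsets of $I_j$. Each $Q_q$ is nonempty, because the sets $U_j$ cover all coordinates.

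Let $|J|<2^r$ and substitute $x_P=\varphi(P\cap J)$. There is an index $i$ such that $|J\cap I_j|<2^{r-1}$ for all $j\ne i$. For such $j$, and for any fixed values of the outer indices, the expression inside $t_j$ depends on $P_j$ only through $P_j\cap J$. By induction we may delete $t_j$ and put $P_j=\emptyset$.

What remains is $t_i\langle c(z_1,\dots,z_N)\rangle_{P_i}$, where $z_q=\varphi(P_i\cap J)$ for $q\in U_i$ and $z_q=\varphi(\emptyset)$ otherwise. By the $i$-th cube identity and idempotence, this equals $\varphi(\emptyset)$. ∎

### 7.2. The instance

Fix $k,d,\ell$, and let $r$ be least with $2^r>k$. Let $W$ be the least even number with
$$W\ge4,\qquad W>2k/\gamma,\qquad W\ge\ell^r+k .$$
Then $W>2k$ and $W=O(\ell\,k^{\log_2\ell})$. Take $\Gamma$ and $\chi$ from Section 5.2, fix an edge $e_0$, and put $\Lambda=d(k+2)+1$.

The instance $\mathbb X$ has *layers* $1,\dots,\Lambda$. Layer $i$ consists of a *gate* $(i,u)$ for every $u\in V$. This gate has a variable $x_{i,u,e}$ for each $e\in E$, and its *output* is $o_{i,u}=x_{i,u,e_0}$. There is one further variable $o$, and we put $o_{0,v}=o$ for all $v\in V$. The constraints are:

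- $o$ is dead;
- $R_{\chi(v)}(o_{i-1,v},x_{i,u,e_1},x_{i,u,e_2},x_{i,u,e_3})$ for every gate $(i,u)$ and every vertex $v$ with incident edges $e_1,e_2,e_3$;
- $o_{\Lambda,u}$ is live for every $u\in V$.

So each gate is a copy of the contradictory parity system, and its equation at $v$ is guarded by gate $v$ of the layer below. There are $O(\Lambda W^2)$ variables, as Theorem 4.1 requires.

The instance is unsatisfiable. In a solution each gate would be entirely dead or entirely live, because $\Gamma$ is connected. A gate whose guards are all dead cannot be live, since $\partial a\neq\emptyset$ for every $a$. By induction on the layers all gates would be dead, contrary to the last group of constraints.

### 7.3. Safe maps

Call a map $\alpha\colon X\to\mathbb Z_2\cup\{\bot\}$ *regular* if $o$ is dead, each gate is entirely dead or entirely live, and all gates of layer $\Lambda$ are live. Let $L_i(\alpha)\subseteq V$ index the live gates of layer $i$, with $L_0(\alpha)=\emptyset$. For a live gate $G$, let $\alpha_G\in\mathbb Z_2^E$ be its vector of values. For $S\subseteq X$ and a gate $G$, let $S_G\subseteq E$ index the variables of $G$ that lie in $S$.

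**Definition 7.2.** Let $1\le j\le\Lambda$. A partial map $h$ with domain $S$, where $|S|\le k$, is *$j$-safe* if it extends to a regular map $\alpha$, called a *witness*, such that

- $L_i(\alpha)=\emptyset$ for all $i<j$, and
- $\partial\alpha_G\subseteq L_{i-1}(\alpha)\cup\beta(S_G)$ for every $i$ and every live gate $G$ of layer $i$.

We denote the set of $j$-safe maps by $\mathcal H_j$.

**Lemma 7.3.** *The sets $\mathcal H_1\supseteq\dots\supseteq\mathcal H_\Lambda$ are families of partial homomorphisms from $\mathbb X$ to $\mathbb G_2$. Each contains the empty map and has local distributions.*

*Proof.* The inclusions are immediate. Closure under restrictions holds because $\beta(S_G)$ can only grow when $S$ shrinks. A regular map that is live only on layer $\Lambda$ is a witness for the empty map.

A witness $\alpha$ satisfies all unary constraints. It violates the constraint of a gate $G$ of layer $i$ at a vertex $v$ only if $G$ is live and $v\in\partial\alpha_G\setminus L_{i-1}(\alpha)$. Then $v\in\beta(S_G)$, so some variable of this constraint lies outside $S$. Hence safe maps are partial homomorphisms.

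Let $h\in\mathcal H_j$ have domain $S$ and witness $\alpha$. For each live gate $G$, say of layer $i$, apply Lemma 5.4(2) with $a=\alpha_G$, $F=S_G$, and $M=L_{i-1}(\alpha)$. For a window $T$, define $\mu_T$ by sampling the live gates independently from their distributions $\nu_{T_G}$ and leaving all other variables dead. These distributions are compatible. Each outcome extends $h$ and has a witness with the same live gates as $\alpha$. ∎

The main lemma says that a stage of cube tests advances through at most $k+2$ layers.

**Lemma 7.4.** *If $j+k+2\le\Lambda$, then $\mathcal H_j$ supports $\mathcal H_{j+k+2}$ over every $\ell$-cube operation $c$.*

*Proof.* Let $h\in\mathcal H_{j+k+2}$ have domain $S$ and witness $\alpha$. Call a gate *free* if it contains no variable of $S$, and let $I_i\subseteq V$ index the free gates of layer $i$. Then $|I_i|\ge W-k\ge\ell^r$.

*The total maps.* Consider a tuple $\mathbf P=(P_j,\dots,P_{j+k})$ of possibly empty sets $P_i\subseteq I_i$. Extend it by
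$$P_i=\emptyset\quad(i<j),\qquad P_i=I_i\cup L_i(\alpha)\quad(i>j+k).$$
We define a regular map $\alpha_{\mathbf P}$ with $L_i(\alpha_{\mathbf P})=P_i$ for all $i$. Since $\alpha$ is dead below layer $j+k+2$, a gate that is not free will be live in $\alpha_{\mathbf P}$ exactly when it is live in $\alpha$.

Fix a vertex $w(P)$ for each $P\subseteq V$, with $w(P)\in P$ if $P\neq\emptyset$. A live gate $G$ of layer $i$ receives its values as follows.

- If $G$ is free, it receives the vector $b_{w(P_{i-1})}$.
- If $G$ is not free, then $i\ge j+k+2$, so $P_{i-1}=I_{i-1}\cup L_{i-1}(\alpha)$. Since $|\beta(S_G)|>W/2>k$, there is a vertex $w\in\beta(S_G)\cap I_{i-1}$. Lemma 5.4(1) gives a vector that agrees with $\alpha_G$ on $S_G$ and whose violated vertices lie in $L_{i-1}(\alpha)\cup\{w\}\subseteq P_{i-1}$. We give $G$ this vector, the same one for all $\mathbf P$.

The maps $\alpha_{\mathbf P}$ have three properties.

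- **(i)** Each $\alpha_{\mathbf P}$ extends $h$.
- **(ii)** If $P_{i-1}\ne\emptyset$, then every live gate of layer $i$ has all its violated vertices in $P_{i-1}$.
- **(iii)** The values on a gate $(i,u)$ depend only on whether $u\in P_i$ and, if so, on $P_{i-1}$.

*The term.* For $j\le i\le j+k$, let $t_i$ be the term of Lemma 7.1 for $I_i$ and $r$. Let
$$t\langle x_{\mathbf P}\rangle_{\mathbf P}=t_j\big\langle\cdots t_{j+k}\langle x_{\mathbf P}\rangle_{P_{j+k}}\cdots\big\rangle_{P_j},$$
where all the $P_i$ range over nonempty sets. We show that $t$ and the corresponding maps $\alpha_{\mathbf P}$ satisfy Definition 5.2.

*Cancellation.* Let $T$ be a window, and substitute $x_{\mathbf P}=\varphi(\alpha_{\mathbf P}|_T)$. One of the $k+1$ layers $j,\dots,j+k$, say layer $s$, is disjoint from $T$. We claim that, for $i=s-1,s-2,\dots,j$ in turn, we may delete $t_i$ and put $P_i=\emptyset$ without changing the value.

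Consider the step for $i$. Either $i+1=s$, or $P_{i+1}$ has already been set to $\emptyset$. In both cases $T$ meets no live gate of layer $i+1$. By (iii), $\alpha_{\mathbf P}|_T$ therefore depends on $P_i$ only through $P_i\cap J$, where $J\subseteq I_i$ indexes the free gates of layer $i$ that meet $T$. As $|J|\le k<2^r$, Lemma 7.1 justifies the step.

We are left with the term $t'=t_s\langle\cdots t_{j+k}\langle\,\cdot\,\rangle\cdots\rangle$, which does not depend on $\varphi$. It is applied to the values $\varphi(\alpha_{\mathbf P}|_T)$ for which $P_i=\emptyset$ when $i<s$ and $P_i\ne\emptyset$ when $i\ge s$.

Each of these $\alpha_{\mathbf P}$ witnesses that $\alpha_{\mathbf P}|_T$ is $j$-safe. The layers below $s$ are dead, and $s\ge j$. Every gate $G$ of layer $s$ has $T_G=\emptyset$, so $\beta(T_G)=V$. The layers above $s$ are covered by (ii). Together with (i), this gives $\alpha_{\mathbf P}|_T\in\mathcal H_j(h,T)$, which proves (1). ∎

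*Proof of Theorem 4.1.* Run the program on $\mathbb X$ and on $\mathbb G_2$. We claim that, at any point where $q$ cube stages have been executed, the members of $\mathcal H_{1+q(k+2)}$ are partial homomorphisms between the current expansions.

This holds initially by Lemma 7.3. Datalog and convex stages maintain it by Lemmas 7.3 and 5.3(1). Cube stages maintain it by Lemmas 7.4 and 5.3(2), since $1+d(k+2)=\Lambda$.

At the end, the empty map is a partial homomorphism. So every nullary relation that holds in the expansion of $\mathbb X$ also holds in the expansion of $\mathbb G_2$. ∎

*Proof of Corollary 4.2.* Each of the algorithms can be written with one relation for each tuple of values, recording the tuples of variables on which these values have been deleted. Enforcing consistency is a Datalog stage, with an extra argument for the fixed variable when needed.

In the linear systems, the weight of each tuple of values is a function symbol. The marginal equations, the equations that set deleted weights to zero, and those that fix the parameters are rules with $O(k)$ variables. Solving these systems over $\mathbb Z$ is thus a stage of 2-cube tests. Asking whether a given weight can be positive in a nonnegative rational solution is a convex test with parameters.

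Hence $d$ passes in item 1 form a program of order 2, constant width, and depth $d$. The algorithms in item 2 are programs of order 2, width $O(k)$, and depth 1. None of these programs rejects a satisfiable instance, so both items follow from Theorem 4.1 with $\ell=2$. ∎

### 7.4. Mal'cev targets

*Proof of Theorem 4.3.* Let $\mathsf t,\mathsf f$ be two letters, and let $C=\{0,1,\mathsf{tt},\mathsf{ft},\mathsf{ff}\}$. The *state* of $0$ and of $1$ is $\mathsf{tf}$, and each other element is its own state. The template $\mathbb C$ has the following relations:

- $Q_\varepsilon(x,y,z)$ for $\varepsilon\in\mathbb Z_2$: either $x,y,z\in\mathbb Z_2$ and $x+y+z=\varepsilon$, or $x=y=z\notin\mathbb Z_2$;
- $\mathrm{Next}(x,y)$: the state of $x$ ends with the letter with which the state of $y$ begins;
- $\mathrm{First}(x)$: the state of $x$ begins with $\mathsf t$;
- $\mathrm{Last}(x)$: the state of $x$ ends with $\mathsf f$.

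*Few subpowers.* Define a ternary operation on $C$ by first taking the letterwise majority of the three states. If the result is not $\mathsf{tf}$, return it. Otherwise some argument lies in $\mathbb Z_2$. Return the sum if all three do, and the first such argument if not.

This operation acts on states by majority, so it preserves Next, First, and Last. It preserves $Q_\varepsilon$ because the state is constant along each tuple of $Q_\varepsilon$. It is a minority operation on $\{0,1\}$ and a majority operation on every other pair. So it is a generalized majority-minority operation [13], and $\mathbb C$ has few subpowers [4].

*The instance.* Suppose that $\mathbb C\le\mathbb B$, where $\mathbb B$ has a Mal'cev polymorphism $p$. Write the reduction as a Datalog stage followed by a parameter-free test, of width at most $k$. Take $\Gamma$ and $\chi$ from Section 5.2.

The instance is a chain of $2^{k+1}-1$ gates. Each gate has a variable for every edge of $\Gamma$, and the constraint $Q_{\chi(v)}$ at every vertex $v$. The variables for a fixed edge $e_0$ in consecutive gates are joined by Next. The first of these variables satisfies First, and the last satisfies Last.

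In a solution, all variables of a gate would share a state, and this state could not be $\mathsf{tf}$. All states would then be $\mathsf{tt}$, contrary to Last. So the instance is unsatisfiable.

*Safe maps.* A *word of rank $r$* is a string of $2^{r+1}$ letters that begins with $\mathsf t$ and ends with $\mathsf f$. Its *places* are its $2^{r+1}-1$ pairs of consecutive letters. A place that reads $\mathsf{tf}$ is a *descent*. A word of rank $k$ prescribes a state for each gate.

Let $\mathcal H$ consist of the restrictions to sets $S$, with $|S|\le k$, of total maps $\alpha$ whose states follow a word of rank $k$ and which satisfy $\partial\alpha_G\subseteq\beta(S_G)$ at each descent $G$. Such an $\alpha$ violates only constraints at vertices in the sets $\beta(S_G)$, so $\mathcal H$ is a family of partial homomorphisms. It has local distributions: keep the word, and apply Lemma 5.4(2) with $M=\emptyset$ independently at each descent.

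By Lemma 5.3, it remains to show that $\mathcal H$ supports over $p$ the family consisting of the empty map. The program will then reject the satisfiable instance $\mathbb C$, a contradiction.

*The term.* For a word $w$ and a set $J$ of places, let $w|_J$ be the list of states at these places. We construct $p$-terms $t_r$, indexed by words of rank $r$, with the following property. For every set $J$ of at most $r$ places, there is a $p$-term $t'$, indexed by words with no descent in $J$, such that
$$t_r\langle\varphi(w|_J)\rangle_w=t'\langle\varphi(w|_J)\rangle_w\qquad\text{for all }\varphi .$$

Let $t_0=x_{\mathsf{tf}}$. Write $\mathsf t^*$ and $\mathsf f^*$ for the constant strings of length $2^{r+1}$, and put
$$t_{r+1}\langle x_w\rangle_w=t_r\big\langle t_r\langle\,p(x_{u\mathsf f^*},\,x_{uv},\,x_{\mathsf t^*v})\,\rangle_v\big\rangle_u .$$
The middle place of these three words reads $\mathsf{ff}$, $\mathsf{ft}$, and $\mathsf{tt}$, so it is never a descent. Let $|J|\le r+1$. There are three cases.

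- If $J$ lies to the left of the middle place, the first two arguments of $p$ agree on $J$. Only $\mathsf t^*v$ remains, and it has no descent in $J$.
- If $J$ lies to the right, the last two arguments agree on $J$. Only $u\mathsf f^*$ remains, and it has no descent in $J$.
- Otherwise each half contains at most $r$ places of $J$. We apply the induction hypothesis to both occurrences of $t_r$.

Finally, for a word $w$ of rank $k$, let $\alpha_w$ follow $w$ and use one fixed vector of $\mathbb Z_2^E$ at all descents. Given $T$ with $|T|\le k$, let $J$ be the set of gates that meet $T$. Then $\alpha_w|_T$ depends only on $w|_J$. It belongs to $\mathcal H$ if $w$ has no descent in $J$, because $\beta(\emptyset)=V$. So $t_k$ and the maps $\alpha_w$ satisfy Definition 5.2. ∎

*Proof of Corollary 4.4.* The first two inclusions are immediate. They are proper by [18] and Theorem 4.3, respectively.

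Let $\mathbb A$ be in the third class. If $\mathbb A$ were not tractable, then $\mathbb G_2\le\mathbb A$ by a gadget reduction [3, 20], and composing reductions would contradict Theorem 1.2. So the third class is contained in the fourth, and $\mathbb G_2$ separates them. ∎

## 8. Conclusion

Guarded linear equations are a universal target for tractable CSPs under local consistency reductions. No bounded number of rounds of Datalog, linear programming, and few subpowers can replace them. Three questions remain.

First, which finite templates belong to the first three classes of Corollary 4.4? In particular, is a tractable CSP solved by a program of bounded depth whenever it admits no gadget reduction from $\mathbb G_p$ for any prime $p$?

Second, can the primes in Theorem 3.3(2) be restricted to those $p$ for which linear equations modulo $p$ have a gadget reduction to $\mathrm{CSP}(\mathbb A)$?

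Finally, our lower bounds use the fact that the rules are positive. Does Theorem 1.2 remain true for reductions definable in fixed-point logic with counting?
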